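# Lieb–Robinson Velocity in Yang–Baxter Spin Chains and Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider spin chains and brickwork circuits generated by a unitary regular solution of the Yang–Baxter equation. We prove that their light cones in operator norm are controlled by the width $a$ of the strip in which the $R$-matrix is holomorphic. The Lieb–Robinson velocity is at most $\pi/a$ for the chain and at most $\tanh(\pi|u|/2a)$ for the circuit with gate $\check R(u,0)$. Both values are attained in the $su(n|m)$ models with $\max(n,m)\ge2$ and in the $so(n)$ and $sp(n)$ models with $n\ge4$. The $R$-matrix need not be of difference form. In particular, the velocity of the Hubbard chain with unit hopping lies between $2$ and $4$ at every coupling and tends to $2$ at weak coupling.

## 1 Introduction

The Lieb–Robinson bound [1] is a basic tool in the theory of quantum lattice systems. It states that commutators of local observables are exponentially small outside a cone $|x|\le vt$. The smallest possible $v$ is the maximal speed of a signal in the system, whatever its state.

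General estimates of this speed are far from optimal. For a chain with nearest-neighbour interaction $h$ they give $v\le 2e\|h\|$, see the review [2]. Wang and Hazzard [3] improved them for particular models. For the Hubbard chain with unit hopping they obtained $4.14$ at $U=1$, $7.05$ at $U=5$, and $12.1$ uniformly in $U$. Exact velocities are known for free systems [4, 5] and for circuits that saturate the geometric light cone [6]. In interacting integrable models, fronts have been related to the dressed velocities of quasiparticles in a given state [7, 8], but these arguments do not bound operator norms. We know of no published exact velocity for such a chain.

In this paper we study this problem for all chains that come from a unitary regular $R$-matrix, and for the corresponding circuits [9]. The simplest family is
$$H=\sum_j P_{j,j+1},\tag{1.1}$$
where $P$ is the permutation of $\mathbb C^n\otimes\mathbb C^n$. We show that its velocity equals $\pi$ for every $n\ge2$. For $n\geq3$ this exceeds both the magnon velocity $2$ and the sound velocity $2\pi/n$ of the antiferromagnet [10].

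Our main tool is the monodromy matrix, which moves operators in one direction only. We show that the time evolution, combined with a sufficiently long translation, coincides up to exponentially small terms with a product of monodromy matrices at complex conjugate points. These points are distributed according to a perturbed harmonic measure, and the light cone is the condition that this measure be positive.

Several ingredients are known. Positive Hermitian forms built from $R$-matrices at conjugate points appear in [11]. Quasi-locality of logarithmic derivatives of transfer matrices, in the Hilbert–Schmidt norm, was found in [12]. Summation over roots by contour integrals is a standard Bethe ansatz technique [13]. The reduction of circuits to rectangles is used in [14].

Section 2 contains definitions and examples. In Section 3 we construct the maps generated by monodromy matrices. The results are listed in Section 4. Section 5 contains the basic estimate, and Sections 6 and 7 derive the upper and lower bounds. The Hubbard $R$-matrix and a lemma based on the Bethe ansatz are treated in the appendices.

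## 2 Basic notions

### 2.1 R-matrices

Let $V=\mathbb C^d$ and $\mathcal S=\{z:|\operatorname{Im}z|<a/2\}$. Let $R(z,z')\in\operatorname{End}(V\otimes V)$ be holomorphic on $\mathcal S\times\mathcal S$, and put $\check R=PR$. We call $R$ *admissible of width $a$* if it is unitary for real $z,z'$ and
$$R_{12}(z_1,z_2)R_{13}(z_1,z_3)R_{23}(z_2,z_3)=R_{23}(z_2,z_3)R_{13}(z_1,z_3)R_{12}(z_1,z_2),\tag{2.1}$$
$$\check R(z,z)=1,\qquad \check R(z,z')\check R(z',z)=1.\tag{2.2}$$
By analytic continuation,
$$R(z,z')^\dagger=R(\bar z,\bar z')^{-1}.\tag{2.3}$$
If $R$ depends only on $z-z'$, the condition of holomorphy refers to the strip $|\operatorname{Im}(z-z')|<a$.

We say that $R$ has *period* $\omega>0$ if
$$R(z+\omega,0)=\chi(z)\,(1\otimes G)\,R(z,0)\,(1\otimes G'),\tag{2.4}$$
where $\chi$ is a scalar function, $G,G'$ are unitary, and $G\otimes G$ commutes with $R(z,0)$.

The *chain* has the Hamiltonian
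$$H=\sum_{j\in\mathbb Z}h_{j,j+1},\qquad h=i\,\partial_z\check R(z,0)\big|_{z=0},$$
and the evolution $\tau_t(A)=e^{itH}Ae^{-itH}$. The *circuit* with real parameter $u$ consists of layers $s=1,2,\dots$. Layer $s$ is the product of the gates $\check R_{j,j+1}(u,0)$ with $j\equiv s \pmod 2$.

The following standard solutions have difference form and width $a=1$.

* **The $su(n|m)$ models** [10]. Here $\check R(z)=(1-iz\Pi)/(1-iz)$, where $\Pi$ is the graded permutation of $\mathbb C^{n|m}\otimes\mathbb C^{n|m}$, and $h=\Pi-1$. This family includes (1.1) and the supersymmetric $t$–$J$ model. The case $su(2|0)$ is *Yang's $R$-matrix*.
* **The $so(n)$ and $sp(n)$ models** with $n\ge4$ [15]. Here
$$\check R(z)=\frac1{1-iz}\Big(1-izP\pm\frac{iz\,Q}{n/2\mp1-iz}\Big).$$
The upper signs refer to $so(n)$, and $Q/n$ is the orthogonal projector onto the invariant vector.
* **The spin-$s$ models** [16]. Here $\check R(z)=\sum_{j=0}^{2s}\mathsf P_j\prod_{k=1}^j\frac{k-iz}{k+iz}$, where $\mathsf P_j$ projects onto total spin $j$.

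### 2.2 Lieb–Robinson velocity

Let $\mathcal A$ be the $C^*$-algebra of the infinite chain. We write $\mathcal A_j$, $\mathcal A_{\le j}$, $\mathcal A_{>j}$ for the subalgebras of the indicated sites, and $\theta$ for the translation $\mathcal A_j\to\mathcal A_{j+1}$. The letters $C,c$ denote positive constants that may change from line to line.

**Definition 2.1.** Let $\Gamma_t$ be the Heisenberg evolution of the chain or of the circuit. Its velocity $v_{\rm LR}$ is the infimum of all $v\geq0$ for which there are $C,\mu>0$ such that
$$\|[\Gamma_t(A),B]\|\le C\,\|A\|\,\|B\|\,e^{-\mu(|x|-vt)}\tag{2.5}$$
for all $j,x\in\mathbb Z$, $t\ge0$, $A\in\mathcal A_{j+x}$ and $B\in\mathcal A_j$.

Larger supports are handled by averaging over unitaries, as in [17]. Let $\mathcal M_1,\mathcal M_2,\dots$ be mutually commuting matrix algebras, and let $B$ lie in the $C^*$-algebra they generate. Then
$$\|[X,B]\|\le2\|B\|\sum_k\ \sup_{W\in U(\mathcal M_k)}\|[X,W]\|.\tag{2.6}$$
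Indeed, successive averaging of $X$ over the groups $U(\mathcal M_k)$ makes it commute with these algebras and changes it by at most the sum on the right.

For an isometric $*$-endomorphism $\Gamma$ commuting with $\theta$, define its *leakage* by
$$\operatorname{lk}(\Gamma,L)=\sup\big\{\|[\Gamma(A),B]\|:\ A\in\mathcal A_{>L},\ B\in\mathcal A_{\le0},\ \|A\|,\|B\|\le1\big\}.$$
It satisfies
$$\operatorname{lk}(\Gamma_1\Gamma_2,L_1+L_2)\le\operatorname{lk}(\Gamma_1,L_1)+2\operatorname{lk}(\Gamma_2,L_2).\tag{2.7}$$
To see this, average $\Gamma_2(A)$ over the unitaries of the sites $\le L_1$. The result is a contraction in $\mathcal A_{>L_1}$ within distance $\operatorname{lk}(\Gamma_2,L_2)$ of $\Gamma_2(A)$.

## 3 Monodromy matrices and chiral maps

### 3.1 Loss of memory

For an interval $I=[j,k]$ and auxiliary copies $b,b_1,\dots,b_n$ of $V$, put
$$T_{b,I}(z)=R_{bk}(z,0)\cdots R_{bj}(z,0),\qquad \mathbb T_I(\mathbf z)=T_{b_1,I}(z_1)\cdots T_{b_n,I}(z_n).$$
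We call the auxiliary copies *lines*, and denote by $\mathsf E$ the normalized partial trace over all of them. A *spectator* is any finite-dimensional tensor factor on which $\mathbb T_I$ does not act. A configuration $\mathbf z\in\mathcal S^n$ is *self-conjugate* if $\bar{\mathbf z}$ is a permutation of $\mathbf z$.

Equation (2.1) gives
$$R_{bb'}(z,z')\,T_b(z)T_{b'}(z')=T_{b'}(z')T_b(z)\,R_{bb'}(z,z').\tag{3.1}$$
Thus reordering the lines amounts to conjugation by a matrix that acts only on the lines and does not depend on $I$.

**Lemma 3.1.** *If $\mathbf z$ is self-conjugate, then $\mathbb T_I(\mathbf z)=\mathcal G^{-1}\mathbb U_I\mathcal G$. Here $\mathbb U_I$ is unitary, and $\mathcal G$ acts on the lines and is independent of $I$. One can choose $\mathcal G^{\pm1}$ bounded when $\mathbf z$ ranges over a compact set.*

*Proof.* By (3.1) we may arrange the lines into real ones and conjugate pairs. A real line is unitary. For a pair, put $W=T_b(z)T_{b'}(\bar z)$ and $g=\check R_{bb'}(z,\bar z)$. Equations (3.1) and (2.3) give
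$$gW=T_b(\bar z)T_{b'}(z)\,g=(W^\dagger)^{-1}g.$$
By (2.2) and (2.3), $g$ is Hermitian and invertible. It equals $1$ for real $z$, so it is positive on all of $\mathcal S$. Hence $g^{1/2}Wg^{-1/2}$ is unitary. ∎

**Lemma 3.2.** *Fix $n$ and a compact subset of $\mathcal S^n$. There are $C,c$ such that for all $\mathbf z$ in this set, all $I$, and all $Y$ acting on the lines and on spectators,*
$$\|\mathbb T_I^{\mp1}Y\mathbb T_I^{\pm1}\|\le C\|Y\|,\qquad \|(1-\mathsf E)(\mathbb T_I^{\mp1}Y\mathbb T_I^{\pm1})\|\le Ce^{-c|I|}\|Y\|.$$

*Proof.* We treat the upper signs; the other case is symmetric. Add $n$ new lines with parameters $\bar{\mathbf z}$. They commute with $Y$, so conjugating $Y$ by $\mathbb T_I(\mathbf z)$ is the same as conjugating it by $\mathbb T_I(\bar{\mathbf z})\mathbb T_I(\mathbf z)$. Lemma 3.1 gives the first bound.

Let $F_I(\mathbf z)$ be the map $Y\mapsto(1-\mathsf E)(\mathbb T_I^{-1}Y\mathbb T_I)$. Split $I$ into a left part $I_1$ and a right part $I_2$. Then $\mathbb T_I=\mathbb T_{I_2}\mathbb T_{I_1}$. The operator $\mathsf E(\mathbb T_{I_2}^{-1}Y\mathbb T_{I_2})$ commutes with $\mathbb T_{I_1}$, and therefore
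$$F_I=F_{I_1}\circ F_{I_2}.\tag{3.2}$$

At $\mathbf z=0$ all $R$-matrices are permutations, and $n$ consecutive sites replace the whole content of the lines. Hence $F_I(0)=0$ for $|I|=n$. By (3.2), $F_I$ vanishes at the origin to order at least $\lfloor|I|/n\rfloor$.

The coordinates $\tanh(\pi z_i/2a)$ identify $\mathcal S^n$ with the unit polydisc. Let $r<r'<1$. The first bound on the polydisc of radius $r'$ and the Schwarz lemma give $\|F_I\|\le C(r/r')^{\lfloor|I|/n\rfloor}$ on the polydisc of radius $r$. ∎

### 3.2 Infinite volume limit

For local $A$ and $I=[-K,K]$, define
$$\gamma_{\mathbf z}(A)=\lim_{K\to\infty}\mathbb T_I(\mathbf z)^{-1}A\,\mathbb T_I(\mathbf z),\qquad \delta_z(A)=\lim_{K\to\infty}\big[A,\,T'_{b,I}(z)T_{b,I}(z)^{-1}\big].$$
For a single real line we write $\alpha_u=\gamma_{(u)}$.

**Proposition 3.3.** *These limits exist locally uniformly, act trivially on the lines, and define holomorphic $\mathcal A$-valued functions. The function $\gamma_{\mathbf z}(A)$ is symmetric in $\mathbf z$. Moreover:*

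1. *For self-conjugate $\mathbf z$, the map $\gamma_{\mathbf z}$ extends to an isometric $*$-endomorphism of $\mathcal A$. It commutes with $\theta$ and maps each $\mathcal A_{\le j}$ into itself. If $\mathbf z'$ is also self-conjugate, then $\gamma_{(\mathbf z,\mathbf z')}=\gamma_{\mathbf z'}\gamma_{\mathbf z}$.*
2. *For self-conjugate $\mathbf z$ and local $A$,*
$$\partial_{z_i}\gamma_{\mathbf z}(A)=\gamma_{\mathbf z}\big(\delta_{z_i}(A)\big).\tag{3.3}$$
3. *We have $\alpha_0=\theta^{-1}$ and $\delta_0=i[H,\cdot\,]$. For every $A\in\mathcal A$,*
$$\tau_t(A)=\lim_{N'\to\infty}(\alpha_{t/N'}\theta)^{N'}(A).\tag{3.4}$$
4. *If $R$ has period $\omega$, then $\delta_{z+\omega}=\delta_z$.*

*Proof.* Let $A$ be supported in $[j_1,j_2]$. The sites to the right of $j_2$ cancel in $\mathbb T_I^{-1}A\mathbb T_I$. Adding a site on the left changes only the $(1-\mathsf E)$ part of this operator, which is exponentially small by Lemma 3.2. This proves the assertions on the first limit. Symmetry follows from (3.1), since the limit is trivial on the lines.

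For the second limit, write
$$T'T^{-1}=\sum_j T_{(j,K]}\,R'_{bj}R_{bj}^{-1}\,T_{(j,K]}^{-1}.$$
Terms with $j>j_2$ commute with $A$. For $j<j_1$, consider $T_{(j,j_1)}R'_{bj}R_{bj}^{-1}T_{(j,j_1)}^{-1}$. Its $\mathsf E$ part commutes with $A$ and with $T_{[j_1,K]}$, and the rest is $O(e^{-c(j_1-j)})$. Thus the commutator equals $T_{(j_2,K]}Y_KT_{(j_2,K]}^{-1}$, where $Y_K$ acts on the line and the sites $\le j_2$ and converges in norm. Lemma 3.2 with the lower signs gives the required limit.

For self-conjugate $\mathbf z$, Lemma 3.1 shows that $\gamma_{\mathbf z}(A)=\lim\mathbb U_I^{-1}A\mathbb U_I$. It also shows that conjugation by $\mathbb T_I$ is bounded uniformly in $I$ on all operators. This gives item 1. It also allows us to pass to the limit in
$$\partial_{z_1}(\mathbb T^{-1}A\mathbb T)=\mathbb T^{-1}\big[A,T_{b_1}'T_{b_1}^{-1}\big]\mathbb T.$$
By symmetry, (3.3) follows for every $i$.

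At $z=0$ we have $T^{-1}\mathcal A_jT=\mathcal A_{j-1}$, and $T'T^{-1}=-i\sum_jh_{j,j+1}$ up to a boundary term. Hence the contractions $\alpha_s\theta$ equal the identity at $s=0$ and have derivative $i[H,\cdot\,]$ there on local operators. Local operators form a core for this generator, so (3.4) is Chernoff's product formula [18].

Finally, (2.4) shows that $T'T^{-1}$ at $z+\omega$ differs from $G_b^{-1}T'T^{-1}G_b$ at $z$ by a scalar. Since $\delta_z(A)$ is trivial on the line, item 4 follows. ∎

### 3.3 Screening

Let $\mathbb T=\mathbb T_{[1,L]}(u,\dots,u)$ have $N$ lines. Define
$$\eta_u(N,L)=\sup_Y\|(1-\mathsf E)(\mathbb T^{-1}Y\mathbb T)\|,\qquad \kappa_u(N,L)=\sup_{W,W'}\|[\mathbb T^{-1}W'\mathbb T,W]\|.$$
Here $Y$ runs over contractions on the lines and spectators, and $W,W'$ over contractions on the lines. Taking $Y$ trivial on $b_1$ shows that $\eta_u$ is non-decreasing in $N$.

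**Lemma 3.4.** *For real $u$, we have $\eta_u(N,L)\le2\kappa_u(N,L)\le2\operatorname{lk}(\alpha_u^N,L)$.*

*Proof.* The map $\mathsf E$ is the average over the unitaries of the lines, and $Y$ commutes with $\mathsf E(\mathbb TW\mathbb T^{-1})$. Therefore
$$\|(1-\mathsf E)(\mathbb T^{-1}Y\mathbb T)\|\le\sup_W\|[Y,\mathbb TW\mathbb T^{-1}]\|\le2\sup_W\|(1-\mathsf E)(\mathbb TW\mathbb T^{-1})\|\le2\kappa_u .$$

For the second inequality, write $\mathbb T_{[-K,K]}=\mathbb T_+\mathbb T\,\mathbb T_-$ and put
$$A=\mathsf E(\mathbb T_+W'\mathbb T_+^{-1})\in\mathcal A_{>L},\qquad B=\mathsf E(\mathbb T_-^{-1}W\mathbb T_-)\in\mathcal A_{\le0}.$$
By Lemma 3.2, conjugation by $\mathbb T_-$ takes $\mathbb T^{-1}W'\mathbb T$ to $\alpha_u^N(A)$ and $W$ to $B$, up to errors that vanish as $K\to\infty$. ∎

## 4 Main results

### 4.1 Upper bounds

Below $K$, $K'$ are the complete elliptic integrals of modulus $k$, and $k'=\sqrt{1-k^2}$.

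**Theorem 4.1.** *Let $R$ be admissible of width $a$. Then*
$$v_{\rm LR}\le\frac\pi a\quad\text{for the chain},\qquad v_{\rm LR}\le\tanh\frac{\pi|u|}{2a}\quad\text{for the circuit}.\tag{4.1}$$
*If $R$ has period $\omega$, then the chain satisfies*
$$v_{\rm LR}\le\frac{2K}{\omega}(1-k'),\qquad\text{where}\quad \frac{K'}K=\frac a\omega.\tag{4.2}$$

These bounds do not involve the local dimension or the norm of $h$. They are proved in Section 6.

### 4.2 Exact velocities

**Theorem 4.2.** *Let $R$ be admissible of width $1$. Suppose that for some two-dimensional $V_0\subset V$, the matrix $\check R(z,0)$ acts on $V_0\otimes V_0$ as a scalar multiple of $1-izP$, or as a scalar multiple of $1+izP$. Then*
$$v_{\rm LR}=\pi\quad\text{for the chain},\qquad v_{\rm LR}=\tanh\frac{\pi|u|}2\quad\text{for the circuit}.\tag{4.3}$$

The proof is given in Section 7.

**Corollary 4.3.** *Equalities (4.3) hold for the $su(n|m)$ models with $\max(n,m)\ge2$, and for the $so(n)$ and $sp(n)$ models with $n\ge4$.*

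*Proof.* In the first case let $V_0$ be spanned by two basis vectors of the same parity. In the other cases take an isotropic plane, for which $Q$ vanishes on $V_0\otimes V_0$. ∎

**Remark 4.4.** Some additional hypothesis is needed for equality. The $su(1|1)$ chain is the XX chain in a field, and its velocity is $2$.

### 4.3 The Hubbard chain

We use the spin form of the Hubbard model, with two commuting sets of Pauli matrices:
$$H_U=\sum_j\Big(\sigma^+_j\sigma^-_{j+1}+\sigma^-_j\sigma^+_{j+1}+\tilde\sigma^+_j\tilde\sigma^-_{j+1}+\tilde\sigma^-_j\tilde\sigma^+_{j+1}+\frac U4\,\sigma^z_j\tilde\sigma^z_j\Big).$$
Fermionic observables that are even in each species remain local in this form. Let $Z_*(k)$ be the maximum of Jacobi's zeta function $Z(x,k)$ over real $x$.

**Theorem 4.5.** *For every $U\ne0$ there is $k\in(0,1)$ with $|U|=2\pi/(KZ_*)$. For any such $k$,*
$$2\le v_{\rm LR}(H_U)\le\frac{2(1-k')}{Z_*(k)}\le4 .$$
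*Moreover, $v_{\rm LR}(H_U)\to2$ as $U\to0$.*

This is deduced from (4.2) in Appendix A.

## 5 Proof of the basic estimate

### 5.1 Domains and Poisson kernels

We use two kinds of domains $\Omega$, with a function $\Phi_w$ for each real $w\in\Omega$.

* **Disc.** Fix $r<1$ and put $\zeta(z)=r^{-1}\tanh(\pi z/2a)$. Let $\Omega=\{|\zeta|<1\}\subset\mathcal S$ and
$$\Phi_w=\Big(\frac{\zeta-\zeta(w)}{1-\zeta(w)\zeta}\Big)^2.$$
* **Annulus**, if $R$ has period $\omega$. Fix $a'<a$. Let $\Omega=\{|\operatorname{Im}z|<a'/2\}/\omega\mathbb Z$ and
$$\Phi_w=k_1\operatorname{sn}^2\big(2K_1(z-w)/\omega,\,k_1\big),\qquad K_1'/K_1=2a'/\omega.$$

In both cases $\Phi_w$ is holomorphic near $\overline\Omega$, real on the real axis, and smooth in $w$. It has modulus one on $\partial\Omega$, and its only zero is a double zero at $w$. The critical values of $\Phi_0$ in $\overline\Omega$ are non-negative.

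The function $-\frac12\log|\Phi_w|$ is the Green function of $\Omega$. Let $p_w>0$ be the outward normal derivative of $\frac12\log|\Phi_w|$ on $\partial\Omega$, and let $\dot p=\partial_wp_w|_{w=0}$. For real $u\in\Omega$ put
$$\Lambda(N,t)=\max_{0\le s\le1}\ \max_{\partial\Omega}\ \frac{Np_{su}+st\,\dot p}{p_0}.$$
Since $\dot p$ takes both signs, we have $\Lambda\ge N$ and $\Lambda\ge c|t|$.

**Proposition 5.1.** *Fix $\Omega$, $u$ and $\varepsilon>0$. There are $C,c$ such that*
$$\operatorname{lk}(\alpha_u^N\tau_t,L)\le Ce^{-cL}$$
*for all even $N\ge0$, all real $t$, and all $L\ge(1+\varepsilon)\Lambda(N,t)$.*

It suffices to prove, for every $\varepsilon>0$, that
$$\|[\alpha_u^N\tau_t(A),B]\|\le Ce^{-cM}\|A\|\|B\|,\qquad A\in\mathcal A_j,\quad B\in\mathcal A_{\le j-M-1},\tag{5.1}$$
whenever $M>0$ is even and $M\ge(1+\varepsilon)\Lambda$. Indeed, for large $L$ we apply (5.1) with $\varepsilon/2$ to each site $j>L$, taking $M\in\{j-1,j-2\}$, and sum by (2.6). Bounded values of $L$ are absorbed into $C$.

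### 5.2 Deformation of the spectral parameters

Let $N'$ be a large even integer and $n=M-N$. Then $n\ge\varepsilon M/(1+\varepsilon)$ and $|t|\le CM$. Fix a one-site contraction $A$ and put $Y(z)=\delta_z(A)$. By Proposition 3.3, $Y$ is holomorphic and single-valued near $\overline\Omega$, with a bound independent of $A$.

We start with $n+N+N'$ lines at the origin and move them through self-conjugate configurations. By (3.3) and isometry,
$$\Big\|\frac d{ds}\gamma_{\mathbf z(s)}(A)\Big\|=\Big\|\sum_i\dot z_i\,Y(z_i)\Big\|.\tag{5.2}$$
We choose the motion so that the right-hand side is exponentially small. In the annular case, paths are lifted to $\mathcal S$ starting from $0$, which preserves self-conjugacy.

Let $\Omega_-\subset\Omega\subset\Omega_+$ be slightly smaller and slightly larger domains of the same shape. We call $\overline\Omega_+\setminus\Omega_-$ the *collar*. The first $n$ parameters are called *nodes*.

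**First stage.** For $0<s\le1$, let the nodes be the $n$ zeros of $\Phi_0^{n/2}+s$ in $\overline\Omega$. They are simple, because $-s$ is not a critical value. They form a self-conjugate set and tend to $0$ as $s\to0$. The other lines stay at the origin.

Since $|\Phi_0|>1$ on $\overline\Omega_+\setminus\overline\Omega$, the residue theorem gives
$$\sum_{\rm nodes}\dot z_iY(z_i)=-\frac1{2\pi i}\oint_{\partial\Omega_+}\frac{Y(z)\,dz}{\Phi_0(z)^{n/2}+s}=O(e^{-cM}).\tag{5.3}$$

**Second stage.** For $0\le s\le1$, place $N$ lines at $su$ and $N'$ lines at $st/N'$. Put
$$\mathcal E_s=\Phi_0^{(M+N')/2}\,\Phi_{su}^{-N/2}\,\Phi_{st/N'}^{-N'/2},\qquad\text{so that}\quad \mathcal E_0=\Phi_0^{n/2}.$$
On $\partial\Omega$ we have $|\mathcal E_s|=1$. The outward normal derivative of $\log|\mathcal E_s|$ there is
$$Mp_0-Np_{su}-st\,\dot p+O(t^2/N')\ \ge\ cM,$$
provided $N'$ is large enough. The second derivatives of $\log|\mathcal E_s|$ are $O(M)$ near $\partial\Omega$, uniformly in $N'$.

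We can therefore choose the collar, independently of $M,N,N',t,s$, so that the normal derivative is at least $cM$ throughout it. Then
$$|\mathcal E_s|\ge e^{cM}\ \text{ on }\partial\Omega_+,\qquad |\mathcal E_s|\le e^{-cM}\ \text{ on }\partial\Omega_-,\tag{5.4}$$
and all zeros of $1+\mathcal E_s$ in the collar are simple and lie on $\partial\Omega$. They depend smoothly on $s$, form a self-conjugate set, and continue the nodes of the first stage. We take them as the nodes.

By the residue theorem,
$$\sum_{\rm nodes}\dot z_iY(z_i)=-\frac1{2\pi i}\Big(\oint_{\partial\Omega_+}-\oint_{\partial\Omega_-}\Big)\,Y\,\frac{\mathcal E_s}{1+\mathcal E_s}\,\partial_s\log\mathcal E_s\,dz .$$
In the collar, $\partial_s\log\mathcal E_s=O(M)$. By (5.4), we may drop the integral over $\partial\Omega_-$ and replace $\mathcal E_s/(1+\mathcal E_s)$ by $1$ on $\partial\Omega_+$. The error is $O(Me^{-cM})$.

The only singularities of $\partial_s\log\mathcal E_s$ in $\Omega_+$ are the polar terms $Nu/(z-su)$ and $t/(z-st/N')$. Hence
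$$\sum_{\rm nodes}\dot z_iY(z_i)=-Nu\,Y(su)-t\,Y(st/N')+O(Me^{-cM}).\tag{5.5}$$
The first two terms cancel the contribution of the $N+N'$ real lines to (5.2).

### 5.3 End of the proof

Let $\gamma$ be the endomorphism defined by the final nodes. Integrating (5.2) over both stages and using (5.3) and (5.5), we obtain
$$\big\|\gamma\,\alpha_u^N\alpha_{t/N'}^{N'}(A)-\theta^{-M-N'}(A)\big\|\le Ce^{-cM}.$$
The constants do not depend on $N'$ or on the position of $A$. Replace $A$ by $\theta^{N'}(A)$ and let $N'\to\infty$. By (3.4) and the isometry of $\gamma$,
$$\limsup_{N'\to\infty}\big\|\gamma\,\alpha_u^N(\alpha_{t/N'}\theta)^{N'}(A)-\theta^{-M}(A)\big\|\le Ce^{-cM},$$
and each term in this sequence bounds, up to an error tending to zero, the distance from $\gamma\,\alpha_u^N\tau_t(A)$ to $\theta^{-M}(A)$. Here $\gamma$ may depend on $N'$, but the errors do not depend on $\gamma$.

Now let $A\in\mathcal A_j$ and $B\in\mathcal A_{\le j-M-1}$. Then $\gamma(B)\in\mathcal A_{\le j-M-1}$ commutes with $\theta^{-M}(A)$. Since $\gamma$ is an isometric homomorphism,
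$$\|[\alpha_u^N\tau_t(A),B]\|=\|[\gamma\,\alpha_u^N\tau_t(A),\gamma(B)]\|\le Ce^{-cM}\|B\|+o(1)\qquad(N'\to\infty).$$
This proves (5.1) and Proposition 5.1. ∎

## 6 Proof of the upper bounds

In this section we prove Theorem 4.1.

### 6.1 Chains

Put $v_\Omega=\max_{\partial\Omega}|\dot p|/p_0$. Then $\Lambda(0,t)\le v_\Omega|t|$. Proposition 5.1 gives (2.5) for $x>0$ and every $v>v_\Omega$; inside the cone we use the trivial bound. The case $x<0$ follows from $\|[\tau_t(A),B]\|=\|[A,\tau_{-t}(B)]\|$. Thus $v_{\rm LR}\le v_\Omega$.

For the disc,
$$\frac{p_w}{p_0}=\frac{1-\zeta(w)^2}{|\zeta-\zeta(w)|^2},\qquad|\zeta|=1.\tag{6.1}$$
Hence $v_\Omega=2\zeta'(0)=\pi/(ar)$. Letting $r\to1$ gives the first bound in (4.1).

For the annulus, $p_w$ is the periodized Poisson kernel of a strip:
$$p_w\big(x\pm\tfrac{ia'}2\big)\ \propto\ \sum_{m\in\mathbb Z}\frac1{\cosh\big(\pi(x-w+m\omega)/a'\big)}\ \propto\ \operatorname{dn}\frac{2K(x-w)}\omega,\qquad\frac{K'}K=\frac{a'}\omega .$$
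On the real axis,
$$(\operatorname{dn}'/\operatorname{dn})^2=1+k'^2-\operatorname{dn}^2-k'^2/\operatorname{dn}^2\le(1-k')^2.$$
Letting $a'\to a$ gives (4.2).

### 6.2 Circuits

For $\nu>0$, we say that *screening holds with ratio $\nu$* if there are $C,c$ such that
$$\eta_u(N,L)\le Ce^{-cL}\qquad\text{whenever }L\ge\nu N.\tag{6.2}$$
By (6.1),
$$\Lambda(N,0)\le N\,\frac{1+|\zeta(u)|}{1-|\zeta(u)|},$$
and the last factor tends to $e^{\pi|u|/a}$ as $r\to1$. Proposition 5.1 and Lemma 3.4 show that screening holds with every ratio $\nu>e^{\pi|u|/a}$. Odd $N$ are covered by monotonicity in $N$.

We now relate the circuit to $\mathbb T$. Each gate is $R(u,0)$ followed by a permutation. The circuit therefore consists of right-moving wires with parameter $u$ that cross left-moving wires with parameter $0$. We regard the former as lines and the latter as sites.

In the commutator (2.5), gates outside the past of $A$ cancel. The remaining gates outside the future of $B$ are removed by a unitary conjugation. For $t\geq1$, the commutator thus either vanishes or has the norm of
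$$[\mathbb T^{-1}A\mathbb T,B],\qquad t=N+L-1,\qquad|x-(L-N)|\le1.\tag{6.3}$$
Here $\mathbb T$ has $N$ lines and $L$ sites, $A$ acts on one of the two spaces of its last gate, and $B$ acts on one of the two spaces of its first gate. Conversely, every commutator of this form occurs in the circuit.

Absorb the gates of site $L$ into $A$ and the gates of site $1$ into $B$. The sites $1$ and $L$ then become spectators, and the norm of (6.3) is at most $2\eta_u(N,L-2)\|A\|\|B\|$.

Let $\tanh(\pi|u|/2a)<v<1$ and $x\ge vt$. Then
$$L\ge\frac{1+v}{1-v}\,N-O(1),\qquad\text{and}\qquad\frac{1+v}{1-v}>e^{\pi|u|/a}.$$
So (6.2) bounds the commutator by $Ce^{-cx}$.

For $x\le-vt$ we exchange the roles of lines and sites. This replaces $R$ by $\tilde R_{12}(z,z')=R_{21}(u-z',u-z)$, which is admissible of the same width and satisfies $\tilde R_{21}(u,0)=R_{12}(u,0)$. The same argument applies, and the second bound in (4.1) follows. ∎

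## 7 Proof of the lower bounds

In this section we prove Theorem 4.2. In view of Theorem 4.1, only the lower bounds are needed.

In finite volume, the tensor power of $V_0$ is invariant under the evolution and under one-site operators that preserve $V_0$. Restriction to this subspace does not increase commutator norms. Complex conjugation exchanges the two signs in $1\mp izP$. We may therefore assume that $R$ is Yang's $R$-matrix.

### 7.1 The minimal screening ratio

The following lemma is proved in Appendix B.

**Lemma 7.1.** *For Yang's $R$-matrix, $\eta_w(1,L)\ge|\tanh(\pi w/2)|^L$ for all real $w$ and all $L$.*

**Proposition 7.2.** *If screening holds with ratio $\nu$ for Yang's $R$-matrix at $u\ne0$, then $\nu\ge e^{\pi|u|}$.*

*Proof.* Screening persists when $\nu$ increases, so we may assume $\nu>1$. For one line with parameter $w$ and $L$ sites, let $\tilde\eta_w(L)$ be the supremum, over contractions $Y$ on the line and spectators, of the distance from $T^{-1}YT$ to the contractions that are trivial on the line. Then $\tilde\eta_w(L)\le\eta_w(1,L)\le2\tilde\eta_w(L)$. We claim that
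$$\tilde\eta_{w+u}(L)\le\tilde\eta_w(N)+\eta_u(N,L).\tag{7.1}$$

Take a line $b$ with parameter $w+u$, a group $J$ of $N$ spaces with parameter $u$, and a group $I$ of $L$ sites with parameter $0$. Repeated use of (3.1) gives
$$T_{b,J}\,T_{b,I}\,\mathbb T_{J,I}=\mathbb T_{J,I}\,T_{b,I}\,T_{b,J},\tag{7.2}$$
where the spaces $J$ serve as lines in $\mathbb T_{J,I}$. Since $R$ has difference form, $T_{b,J}$ is the monodromy matrix at $w$.

Conjugate a contraction $Y$ on $b$ and spectators by the left-hand side of (7.2). After the first factor it is within $\tilde\eta_w(N)$ of a contraction on $J$ and spectators, which commutes with $T_{b,I}$. After the last factor, that contraction is within $\eta_u(N,L)$ of a contraction $Y'$ on $I$ and spectators.

Conjugation by the right-hand side of (7.2) gives $T_{b,J}^{-1}(T_{b,I}^{-1}YT_{b,I})T_{b,J}$. Since $Y'$ commutes with $T_{b,J}$, we obtain (7.1).

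Now choose $N_1$ large and put $N_{m+1}=\lceil\nu N_m\rceil$. By (7.1) and (6.2),
$$\eta_{mu}(1,N_m)\le2C\sum_{i\ge1}e^{-cN_i}\le\tfrac12\qquad\text{for all }m.$$
Lemma 7.1 then forces $N_m\ge c\,e^{\pi m|u|}$ for large $m$. Since $N_m\le C\nu^m$, the proposition follows. ∎

### 7.2 Circuits

The case $u=0$ is trivial. Suppose that $u\ne0$ and that (2.5) holds with some $v<1$.

Apply (2.6) twice to $\kappa_u(N,L)$. This bounds it by commutators between one outgoing line and one incoming line. Each of these either vanishes or has the form (6.3), with $L$ sites and at most $N$ lines. Hence
$$\kappa_u(N,L)\le CN^2e^{-\mu(L-N-v(N+L))}.$$
By Lemma 3.4, screening holds with every ratio $\nu>(1+v)/(1-v)$. Proposition 7.2 gives $(1+v)/(1-v)\ge e^{\pi|u|}$, that is, $v\ge\tanh(\pi|u|/2)$.

### 7.3 Chains

Suppose that $\tau_t$ satisfies (2.5) with some $v$. By (2.6), for every $v'>v$ we have $\operatorname{lk}(\tau_t,L)\le Ce^{-cL}$ whenever $L\ge v't\ge0$.

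Fix a disc $\Omega$ and a small $u>0$, and write
$$\alpha_u^N=(\alpha_u^N\tau_{-Nu})\,\tau_{Nu}.$$
Taylor's formula gives $\Lambda(N,-Nu)\le N(1+C_0u^2)$, with $C_0$ independent of $u$. We apply Proposition 5.1 to the first factor and combine the two factors by (2.7). Lemma 3.4 then shows that screening holds with every ratio $\nu>1+vu+C_0u^2$.

By Proposition 7.2,
$$e^{\pi u}\le1+vu+C_0u^2 .$$
Letting $u\to0$ gives $v\ge\pi$. This completes the proof of Theorem 4.2. ∎

## 8 Conclusion

We have bounded the light cone of every admissible Yang–Baxter chain and circuit in terms of the domain of holomorphy of its $R$-matrix. The upper bounds use neither crossing symmetry nor a Bethe ansatz solution. They are exact for the unitary, orthogonal and symplectic families, where the velocity is independent of the rank.

Two natural cases are settled only in part. For the spin-$s$ chains with $s\ge1$, our bound $\pi$ coincides with the spinon velocity obtained in [16], but we have not proved the matching lower bound. For the Hubbard chain, we determine the velocity only within a factor of two at a general coupling.

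## A The Hubbard R-matrix

In this appendix we prove Theorem 4.5. A spin flip of one species changes the sign of $U$, so we assume $U>0$.

### A.1 Shastry's solution

For one species, let $r(\lambda)$ act as $\cos\lambda$ on $\uparrow\uparrow$ and $\downarrow\downarrow$, and as $\left(\begin{smallmatrix}\sin\lambda&1\\1&\sin\lambda\end{smallmatrix}\right)$ on the span of $\uparrow\downarrow$ and $\downarrow\uparrow$. Let $\mathsf r(\lambda)$ be the product of two such matrices, one for each species, and let $\Sigma=\sigma^z\tilde\sigma^z$. Shastry's matrix [19] is
$$\mathcal R=\cosh(\varphi-\varphi')\,\mathsf r(\lambda-\lambda')+\frac{\cos(\lambda-\lambda')}{\cos(\lambda+\lambda')}\sinh(\varphi-\varphi')\,\mathsf r(\lambda+\lambda')\,\Sigma_1 .$$
It satisfies the Yang–Baxter equation [20] when each pair $(\lambda,\varphi)$ lies on the curve
$$\sinh2\varphi=\frac U4\sin2\lambda.\tag{A.1}$$

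The matrices $\mathsf r(\lambda)$ commute with each other, and
$$\mathsf r(-\lambda)=\Sigma_1\mathsf r(\lambda)\Sigma_2=\Sigma_2\mathsf r(\lambda)\Sigma_1,\qquad\mathsf r(\lambda)\mathsf r(-\lambda)=\cos^4\lambda.$$
Let $\mathcal R^{\rm op}$ be $\mathcal R$ with both the spaces and the parameters exchanged. These identities give $\mathcal R\mathcal R^{\rm op}=\rho$, where
$$\rho=\cos^2(\lambda-\lambda')\cos^2\!\lambda\,\cos^2\!\lambda'\,(1+x_+x_-')(1+x_-x_+'),\qquad x_\pm=e^{\pm2\varphi}\tan\lambda .$$
They also give $\mathcal R^\dagger=\mathcal R^{\rm op}$ when $\lambda,\lambda',\varphi,\varphi'$ are imaginary.

If all of $|x_\pm|,|x'_\pm|$ are less than one, then so are $|\tan\lambda|$ and $|\tan\lambda'|$. In that case $\cos(\lambda\pm\lambda')\ne0$ and $\rho\ne0$.

### A.2 Uniformization

We use the classical value $Z(K/2)=(1-k')/2$, which gives
$$Z_*\ge(1-k')/2.\tag{A.2}$$
The continuous function $KZ_*$ tends to $0$ as $k\to0$, and to $\infty$ as $k\to1$ by (A.2). So there is $k$ with $U=2\pi/(KZ_*)$.

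Let $\mathrm H$ be Jacobi's eta function. On the strip $\mathcal S=\{|\operatorname{Im}z|<K'\}$ put
$$w(z)=\frac{\mathrm H'(z)}{Z_*\,\mathrm H(z)} .$$
This function has period $2K$ and one simple pole per period, at $z=0$. It is real on the real axis, and
$$w(x\pm iK')=Z(x)/Z_*\mp iU/4 .$$

Thus the boundary is mapped into the two slits $[-1,1]\mp iU/4$. By the argument principle, every value off the slits is taken exactly once per period. No value on a slit is taken in $\mathcal S$. Otherwise some nearby value off the slits would be taken both near that interior point and near a boundary point.

The map $x\mapsto x^{-1}-x$ sends the unit disc conformally onto the complement of $[-2i,2i]$ in the Riemann sphere. Hence
$$x_\pm^{-1}-x_\pm=2iw\mp U/2\tag{A.3}$$
defines holomorphic periodic functions $x_\pm(z)$ with $|x_\pm|<1$. Their only zeros are simple zeros at the poles of $w$. Define
$$\varphi=\tfrac14\log(x_+/x_-),\qquad\varphi(0)=0,\qquad\lambda=\arctan(x_-e^{2\varphi}).$$
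These functions are holomorphic on $\mathcal S$. Subtracting the two equations (A.3) gives (A.1). For real $z$ we have $\bar x_-=-x_+$, so $\lambda$ and $\varphi$ are imaginary.

It follows that $R=\mathcal R/\sqrt\rho$, with the branch equal to $1$ on the diagonal, is admissible of width $a=2K'$.

We have $R(z,0)\propto\mathsf r(\lambda)e^{\varphi\Sigma_1}$. Under $z\to z+2K$, the function $\varphi$ changes by $i\pi m/2$ for some integer $m$, and $\lambda$ is multiplied by $(-1)^m$. Therefore (2.4) holds with $\omega=2K$, $G=\Sigma^m$ and $G'=1$.

Finally, $\lambda=-iZ_*z/2+O(z^2)$ and $\varphi=U\lambda/4+O(z^2)$. The Hamiltonian of $R$ is thus $H=(Z_*/2)H_U$.

### A.3 The bounds

Inequality (4.2) gives $v_{\rm LR}(H)\le1-k'$. Hence $v_{\rm LR}(H_U)\le2(1-k')/Z_*$, which is at most $4$ by (A.2).

If $U\to0$, then $KZ_*\to\infty$, so $k\to1$. In this limit $Z(x,k)\to\tanh x$ for each $x$. Thus $\liminf Z_*\ge1$, and the upper bound has limit superior at most $2$.

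For the lower bound, evaluate the commutator of $\sigma^-_x(t)$ and $\sigma^+_0$ in the state with all spins down. Its modulus is the one-particle amplitude $|J_x(2t)|$. At $x=2t$ this is of order $x^{-1/3}$, which excludes (2.5) for every $v<2$. ∎

## B Proof of Lemma 7.1

We use the following facts about the periodic spin-$\frac12$ Heisenberg antiferromagnet of even length $L$.

* Its ground state is a nonzero Bethe vector with $L/2$ distinct real roots $\lambda_j$, symmetric under $\lambda\to-\lambda$ [21, 22].
* For every bounded Lipschitz function $g$ [22],
$$\frac1L\sum_jg(\lambda_j)\longrightarrow\int_{\mathbb R}\frac{g(\lambda)\,d\lambda}{2\cosh\pi\lambda}.\tag{B.1}$$
* On this vector, the transfer matrix $\mathcal T(z)=\operatorname{tr}_bT_{b,[1,L]}(z)$, built from $R=(z+iP)/(z+i)$, has the eigenvalue [23]
$$\big(1+\mathfrak a(z)\big)\prod_j\frac{z-\lambda_j-i/2}{z-\lambda_j+i/2},\qquad \mathfrak a(z)=\Big(\frac z{z+i}\Big)^L\prod_j\frac{z-\lambda_j+3i/2}{z-\lambda_j-i/2}.$$

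Let $F_L(z)$ be the map $F_{[1,L]}$ of Lemma 3.2 for one line. We give it the norm in which the supremum includes spectators, so that $\|F_L(z)\|=\eta_z(1,L)$. This map is holomorphic for $|\operatorname{Im}z|<1/2$ and has a zero of order at least $L$ at $z=0$. Hence
$$f_L(z)=\frac1L\log\big\|F_L(z)\,\tanh(\pi z/2)^{-L}\big\|$$
is subharmonic.

By (3.2), the sequence $Lf_L$ is subadditive. So $f=\lim f_L=\inf f_L$ exists, and it is a decreasing limit along $L=2^m$. Thus $f$ is subharmonic or identically $-\infty$.

On the disc $|\tanh(\pi z/2)|\le r$, the first bound of Lemma 3.2 and the maximum principle give $f_L\le L^{-1}\log C(r)-\log r$. Letting $L\to\infty$ and then $r\to1$, we find $f\le0$.

It remains to show that $f(0)\ge0$. The maximum principle then gives $f\equiv0$, so $f_L\ge0$ everywhere, which is the assertion of the lemma.

For real $z$, the completeness relation for the Pauli matrices gives
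$$\mathcal T^\dagger\mathcal T-1=\sum_{\beta=x,y,z}\mathsf E\big(\sigma_b^\beta\,F_L(\sigma_b^\beta)\big).$$
Taking the expectation in the ground state, we obtain
$$3\|F_L(z)\|\ge\big|\,|1+\mathfrak a(z)|^2-1\big|.$$
The coefficient of $z^L$ in $\mathfrak a$ is real, because $L$ is even and the roots are symmetric. Letting $z\to0$ therefore gives
$$Lf_L(0)\ \ge\ \log\frac23+\frac12\sum_j\log\frac{\lambda_j^2+9/4}{\lambda_j^2+1/4}-L\log\frac\pi2 .$$
By Parseval's formula and Wallis's product,
$$\int_{\mathbb R}\frac{d\lambda}{4\cosh\pi\lambda}\,\log\frac{\lambda^2+9/4}{\lambda^2+1/4}=\int_0^\infty e^{-y}\tanh\frac y2\,\frac{dy}y=\log\frac\pi2 .$$
Together with (B.1), this gives $f(0)\ge0$. ∎
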